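\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rank}

\title[Virtual abelianity of fundamental groups]
{Virtual abelianity of fundamental groups of varieties with nonpositive cotangent bundle in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
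\subjclass[2020]{14F35 (Primary), 14G17, 14J60 (Secondary)}
\keywords{\'Etale fundamental group, Shafarevich map, Numerically flat bundle}

\begin{document}
\begin{abstract}
We prove that the \'etale fundamental group of a projective smooth variety $X$ of characteristic $p>0$ with $\mu_{\max}(\Omega^1_X)\le 0$ has an open subgroup which is the fundamental group of an Abelian variety. This confirms an expectation of Baudin, Patakfalvi and Zhang, in every dimension and for every $p$.
\end{abstract}

\maketitle

\section{Introduction}

A projective variety whose cotangent bundle has no positive part should have a small fundamental group. Over the complex numbers, results of this kind rest on analysis. In this paper we prove such a result in characteristic $p>0$, for the whole \'etale fundamental group. We assume neither ordinarity nor liftability, and the anticanonical class need not be nef.

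\subsection{Problems}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ be a projective smooth and connected variety of dimension $d$ over $k$, and $H$ an ample divisor. For a torsion-free sheaf $V$ we put $\deg V=c_1(V)\cdot H^{d-1}$ and $\mu(V)=\deg V/\rk V$. The largest slope of a nonzero subsheaf of $V$ is denoted by $\mu_{\max}(V)$. We write $\pi_1(X)$ for the \'etale fundamental group, and $q(X)$ for the dimension of the Albanese variety $\Alb(X)$.

\begin{definition}
We say that $X$ is nonpositive if $\mu_{\max}(\Omega^1_X)\le 0$ for some ample divisor $H$.
\end{definition}

This property is preserved by finite \'etale coverings and by extensions of $k$. J.~Baudin, Z.~Patakfalvi and Y.~Zhang expect an affirmative answer to the following problem \cite[Section 1.2]{BPZ}.

\begin{problem}\label{prob}
Suppose $X$ is nonpositive. Is $\pi_1(X)$ virtually Abelian, that is, does it have an Abelian open subgroup?
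\end{problem}

In characteristic $0$ a nonpositive variety is special in the sense of F.~Campana (see \cite[Section 1.2]{BPZ}). There the problem is a case of Campana's abelianity conjecture \cite{Ca2}, a proof of which is given in the recent preprint \cite{OA}.

In characteristic $p$ several special cases are known. V.~B.~Mehta and V.~Srinivas showed that an ordinary variety with trivial tangent bundle is an \'etale quotient of an Abelian variety \cite{MS}. S.~Ejiri proved virtual abelianity for globally $F$-split varieties with $-K_X$ semiample and with augmented irregularity at least $d-2$ (see \cite[Remark 1.8]{BPZ}). For general nonpositive varieties, the known results concern linear objects. H.~Esnault and A.~Shiho studied their convergent isocrystals \cite{ES}. Baudin, Patakfalvi and Zhang showed that their $F$-isocrystals have constant Newton polygons \cite[Theorem C]{BPZ}, which N.~Tsuzuki and M.~D'Addezio had proved for Abelian varieties \cite{Ts}, \cite{DA}.

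\subsection{Abelianity results}
We solve Problem \ref{prob} in the following precise form.

\begin{theorem}\label{main0} \mbox{\rm (Theorem \ref{main})}
Let $X$ be a nonpositive variety over an algebraically closed field of characteristic $p>0$. There is a connected finite \'etale covering $Y\to X$ such that the Albanese map of $Y$ is surjective and induces an isomorphism
$$
\pi_1(Y)\cong\pi_1(\Alb(Y)).
$$
In particular $\pi_1(X)$ is virtually Abelian.
\end{theorem}

The proof converts \'etale coverings into infinitesimal ones. Let $s:X\dashrightarrow S$ be the Shafarevich map of $X$, and put $\delta=\dim S$. Let $\cA_e$ be the normalization of $\cO_X$ in $k(X)\cdot k(S)^{1/p^e}$. Sections on \'etale coverings generate $\cA_e$-modules inside the Frobenius direct images $F^n_*\cL$ of a fixed line bundle $\cL$. On a curve through a generic point, these modules have slope $O(p^{-n})$. On the other hand, a subsheaf of $\cA_e$ of positive degree on that curve would bound their slopes from below, independently of $n$. Comparing the two estimates, we find that $\cA_e$ is numerically flat (Theorem \ref{flat}).

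We then specialize to $\Fbar$. A hyperplane section of $S$ gives a nef divisor $D$ on $X$, and there are projectively flat bundles with $c_1/\mathrm{rank}=D/p^e$ for every $e$. If all \'etale coverings had irregularity less than $\delta$, the structure of the fundamental group scheme would give similar bundles of too small a rank on a fiber of a map to an Abelian variety. Their Chern numbers would not be integers (Theorem \ref{irr}).

Several of the tools are adapted from known arguments. The Shafarevich map is due to J.~Koll\'ar and Campana \cite{Ko}, \cite{Ca1}. We repeat their argument in our setting in Appendix \ref{app}. Proposition \ref{crit} is an analogue of a theorem of A.~H\"oring and T.~Peternell \cite{HP}, and Lemma \ref{sesh} is an analogue of a theorem of G.~and L.~F.~Di Cerbo \cite{DD}. The use of the Frobenius trace follows \cite{Kee} and \cite{MuS}. The central extensions in Section \ref{end4} are modelled on D.~Mumford's theta groups \cite[Section 23]{Mu}. Two of our inputs are quoted from preprints, namely \cite[Theorem C]{BPZ} and K.~Kedlaya's crystalline companions \cite{Ke2}. Both are used only in Proposition \ref{padic}.

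\subsection{Applications}
The varieties in (1)--(3) below are nonpositive (see \cite[Remark 1.7]{BPZ} and the references there). Moreover $\pi_1$ is a birational invariant of projective smooth varieties. Hence we obtain the following.

\begin{corollary}
A projective smooth variety over $k$ has virtually Abelian fundamental group if it is birational to a nonpositive variety $X$. For example, $X$ may be any projective smooth variety satisfying one of the following:
\begin{enumerate}
\item $X$ is globally $F$-split;
\item $X$ is quasi-$F$-split and $K_X\equiv0$;
\item $X$ is not uniruled, $K_X\equiv 0$ and $p\ge(d-1)(d-2)$.
\end{enumerate}
\end{corollary}

The isotriviality theorems \cite[Theorems A and B]{BPZ} are proved under either of two hypotheses on the base: that its fundamental group is virtually solvable, or that it is birational to a nonpositive variety. The corollary shows that the second hypothesis implies the first.

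\section{Numerically flat bundles}

In this section $X$ is nonpositive of dimension $d\ge2$, and $H$ is very ample. We write $F$ for the absolute Frobenius. Pullbacks of line bundles are often denoted by the same letter.

\subsection{Slopes}
A vector bundle is numerically flat if it and its dual are nef.

\begin{proposition}\label{known}
\begin{enumerate}
\item \mbox{\rm (\cite[Theorem 2.1]{MR})} Any semistable sheaf on $X$ is strongly semistable.
\item \mbox{\rm (\cite[Theorem 3.2]{La1}, \cite[Theorem 4.1, Proposition 5.1]{La2})} A semistable torsion-free sheaf $V$ of degree $0$ satisfies $\ch_2(V)\cdot H^{d-2}\le0$. If $V$ is reflexive, equality holds if and only if $V$ is a numerically flat bundle.
\item \mbox{\rm (\cite{La1}, \cite{La2})} Numerically flat bundles have numerically trivial Chern classes, and those of a given rank form a bounded family. They form a Tannakian category, which is closed under kernels, cokernels and extensions of coherent sheaves.
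\end{enumerate}
\end{proposition}

By (2) and the additivity of $\ch_2$, a saturated subsheaf of degree $0$ of a numerically flat bundle is numerically flat.

Let $I$ be the ideal of the diagonal in $X\times X$. We regard $\mathcal P_e=\cO_{X\times X}/I^{[p^e]}$ as an $\cO_X$-algebra by the first projection. For a line bundle $L$ we have $F^{e*}F^e_*L=\mathcal P_e\otimes p_2^*L$.

\begin{lemma}\label{push}
For any line bundle $L$ we have $\mu_{\max}(F^e_*L)\le p^{-e}\deg L$.
\end{lemma}

\begin{proof}
Let $T^m(V)$ be the part of degree $m$ of the quotient of $\mathrm{Sym}(V)$ by the $p^e$-th powers of linear forms. The $I$-adic graded pieces of $F^{e*}F^e_*L$ are the $L\otimes T^m(\Omega_X^1)$. Let $\Omega_i$ be the Harder--Narasimhan factors of $\Omega^1_X$. Outside codimension $2$, the bundle $T^m(\Omega^1_X)$ is filtered by the $\bigotimes_iT^{m_i}(\Omega_i)$. These are semistable of slope $\sum m_i\mu(\Omega_i)\le0$, by Proposition \ref{known} (1) and \cite[Theorem 3.23]{RR}.
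\end{proof}

\subsection{A criterion of numerical flatness}\label{generic}
Suppose that $X$ and $H$ are defined over an algebraically closed subfield $k_0$ over which $k$ has infinite transcendence degree. A point of $X(k)$ is called \emph{generic} if it lies on no proper subvariety defined over $k_0$. A \emph{moving curve} is a morphism $\nu:C\to X$ from a projective smooth connected curve whose image contains a generic point. For a sheaf $V$ on $X$ we put $V_C=\nu^*V/(\mathrm{torsion})$.

\begin{proposition}\label{crit}
Let $V$ be a semistable reflexive sheaf of degree $0$ defined over $k_0$. Suppose that, for every moving curve $C$, the bundle $V_C$ has no line subbundle of positive degree. Then $V$ is a numerically flat bundle.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the surface cut out by $d-2$ members of $|H|$ which are generic over $k_0$. Then $V$ is locally free along $\Sigma$, and it suffices to show $\ch_2(V|_\Sigma)=0$.

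Let $P\to\Sigma$ be the bundle of complete flags of $V^\vee|_\Sigma$. Let $N_i$ be the determinant of the universal quotient of rank $i$, for $0\le i\le\rk V$. The class $\Lambda=\sum N_i$ is relatively ample. By hypothesis $V^\vee$ is nef on every moving curve in $\Sigma$. Let $Z\subset P$ be a subvariety dominating $\Sigma$. Then $N_i$ has nonnegative degree on every covering family of curves on $Z$. So $N_i|_Z$ is pseudo-effective, by the duality between pseudo-effective divisors and movable curves, which holds in any characteristic \cite[Theorem 2.22]{FL}.

If $\dim Z=j+2$ and $Z_\eta$ is the generic fiber over $\Sigma$, we put
$$
h(Z)=\frac{\Lambda^{j+1}\cdot H\cdot Z}{\Lambda^j\cdot Z_\eta}.
$$
We have $h(P)=0$ because $\deg V=0$. Suppose $j\ge1$, and let $\varepsilon>0$ be rational. The class $\Lambda+\varepsilon H$ is big on $Z$, so it is represented by an effective $\mathbb Q$-divisor $\sum a_lZ_l$. A component $Z_l$ which does not dominate $\Sigma$ has $\Lambda^j\cdot H\cdot Z_l\ge0$, since $\Lambda$ is relatively ample. Intersecting with $\Lambda^j\cdot H$, and with $\Lambda^{j-1}$ on the generic fiber, we find a dominating component with $h(Z_l)\le h(Z)+\varepsilon H^d$.

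By induction, for any $\varepsilon>0$ there is a surface $Z$ dominating $\Sigma$ with $h(Z)\le\varepsilon$. We replace $Z$ by a resolution, and let $m$ be its degree over $\Sigma$. On $Z$ we have $0\le N_i\cdot H\le\varepsilon m$. Fix $c>0$ such that all $N_i+cH$ are nef on $P$. Then $N_i\cdot(N_i+cH)\ge0$, so $N_i^2\ge-c\varepsilon m$. By the Hodge index theorem,
$$
\|N\|^2=2(N\cdot H)^2/H^2-N^2
$$
defines a norm on numerical classes on $Z$, and $|N^2|\le\|N\|^2$. We have $\|N_i\|^2=O(\varepsilon)m$, with a constant independent of $Z$. Therefore
$$
m\,\ch_2(V|_\Sigma)=\tfrac12\sum_i(N_i-N_{i-1})^2=O(\varepsilon)m.
$$
Letting $\varepsilon\to0$ finishes the proof.
\end{proof}

\subsection{$p$-adic representations}

\begin{proposition}\label{padic}
Suppose $k=\Fbar$, and let $X_0$ be a model of $X$ over a finite field. In any continuous representation of $\pi_1(X_0)$ on a finite dimensional $\mathbb Q_p$-space, an open subgroup of $\pi_1(X)$ acts unipotently.
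\end{proposition}

\begin{proof}
It suffices to show that an irreducible $\overline{\mathbb Q}_p$-representation $\rho$ of $\pi_1(X_0)$ has finite image on $\pi_1(X)$. By class field theory we may twist $\rho$ so that its determinant has finite order. It corresponds to an irreducible unit-root convergent $F$-isocrystal \cite[Theorem 2.1]{Cr}, which is overconvergent since $X_0$ is proper. Its Frobenius eigenvalues are algebraic numbers of absolute value $1$ at all places not above $p$ \cite{Ab}, \cite{AE}, \cite{Ke1}.

For any automorphism of $\overline{\mathbb Q}$, the conjugate eigenvalues are those of an irreducible $F$-isocrystal on $X_0$ with determinant of finite order \cite{Ke2}. This companion has constant Newton polygons, as does any $F$-isocrystal on a nonpositive variety \cite[Theorem C]{BPZ}. So it has a slope filtration \cite[Corollary 2.6]{Ts}. Being irreducible it is isoclinic, and its slope is $0$.

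By Kronecker's theorem the Frobenius eigenvalues of $\rho$ are roots of unity. They have bounded degree over $\mathbb Q_p$, hence bounded order. By Chebotarev's theorem the character of $\rho$ takes finitely many values. Since $\rho$ is irreducible, its image is finite.
\end{proof}

\section{Numerical flatness along the Shafarevich map}

In this section $X$ is nonpositive of dimension $d\ge 2$, and $k_0\subset k$ is as in Section \ref{generic}. We put $K=k(X)$.

\subsection{The Shafarevich map}
A variety $Z$ with a morphism to $X$ is called \emph{small} if the fundamental group of its normalization has finite image in $\pi_1(X)$. The next proposition is proved in Appendix \ref{app}.

\begin{proposition}\label{shaf}
There is a dominant rational map $s:X\dashrightarrow S$ to a normal projective variety, defined over $k_0$ and with $k(S)$ algebraically closed in $K$, which has the following properties. Let $x$ be a generic point and $t=s(x)$.
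\begin{enumerate}
\item An open subset of $X$ is proper and flat over a smooth neighborhood of $t$ via $s$.
\item The support of the fiber $\Phi$ over $t$ is the largest small subvariety through $x$, and $\pi_1(\Phi)$ has finite image in $\pi_1(X)$.
\item Any small curve which meets $\Phi$ is contained in $\Phi$.
\end{enumerate}
\end{proposition}

We put $\delta=\dim S$. By (2) it does not change under finite \'etale coverings. After such a covering the following condition holds, and it persists under further coverings:
$$
\pi_1(\Phi)\to\pi_1(X)\ \mbox{is trivial.}\leqno{(\ast)}
$$
We identify $F^e_*\cO_X$ with $\cO_X^{1/p^e}$. A section $v$ of a line bundle $L$, regarded as a section of $F^e_*L$, is written $v^{1/p^e}$. We put
$$
K_e=K\cdot k(S)^{1/p^e},\qquad \cA_e=\cO_X^{1/p^e}\cap K_e .
$$
Thus $\cA_e$ is a saturated subalgebra of $F^e_*\cO_X$, and $\Spec\cA_e$ is normal.

\begin{theorem}\label{flat}
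Suppose $(\ast)$ and $\delta\ge1$. Then $K$ is separable over $k(S)$, and $\cA_e$ is a numerically flat bundle for every $e$.
\end{theorem}

We keep these hypotheses in the rest of this section.

\subsection{Sections on \'etale coverings}
Let $Y$ run over the connected finite \'etale Galois coverings of $X$, pointed over $x$. By $(\ast)$ the fiber $\Phi$ lifts isomorphically to compatible subschemes $\Phi_Y\subset Y$. The formal completion of $Y$ along $\Phi_Y$ is identified with the completion $\widehat X$ of $X$ along $\Phi$. Let $\cI$ and $\cI_Y$ be the ideals of $\Phi$ and $\Phi_Y$. The blowing up of $\cI_Y$ has exceptional divisor $E\cong\Phi\times\mathbb P^{\delta-1}$, and $\cO(-E)|_E=\cO(1)$.

\begin{lemma}\label{sesh}
For any integer $M>0$ there is a $Y$ such that $H-ME$ is nef on the blowing up of $\cI_Y$.
\end{lemma}

\begin{proof}
For $f:Y\to X$, the bundle $f_*\cO_Y\otimes\omega_X((d+1)H)$ is a quotient of $f_*F^n_*\big(\omega_Y((d+1)p^nH)\big)$ by the trace map. The latter is $0$-regular for large $n$ by Serre vanishing. Hence there is a $c>0$ such that $f_*\cO_Y(cH)$ is globally generated for every $Y$. In other words, $H^0(Y,cH)$ separates the points of each fiber of $f$.

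Put $m=cM$, and let $V_m$ be the kernel of
$$
\varinjlim_YH^0(Y,cH)\longrightarrow H^0(X,\cO(cH)/\cI^m(cH)).
$$
It has finite codimension. It generates an ideal on $\widehat X$, which is already generated by finitely many sections defined on one $Y$. Let $B\subset Y$ be their common zero set.

We claim that every curve $C\subset B$ which meets $\Phi_Y$ lies in $\Phi_Y$. Otherwise $C$ is not small, by Proposition \ref{shaf} (3). For $Y'\to Y$, a branch of $C$ at a point of $\Phi_Y$ lifts to a branch, at $\Phi_{Y'}$, of an irreducible curve $C'\subset Y'$. All sections in $V_m\cap H^0(Y',cH)$ vanish on this branch, and hence on $C'$. The degree of $C'$ over its image in $X$ is therefore at most the codimension of $V_m$. But these degrees are unbounded, since $C$ is not small. This proves the claim.

Now let $\Gamma$ be a curve in the blowing up. If $\Gamma$ lies in $E$ or is disjoint from $E$, then $(cH-mE)\cdot\Gamma\ge0$. In the remaining case one of our sections gives, by the claim, a section of $cH-mE$ which does not vanish on $\Gamma$.
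\end{proof}

Let $X_R$ be the proper scheme over $R=\cO_{S,t}$ obtained from $s$, and $X_\eta$ its generic fiber. By Serre vanishing for the kernel of the trace $F_*\omega_X\to\omega_X$, we can fix $j>0$ such that
$$
\mathrm{Tr}^l:H^0(X_R,\omega_X(jp^lH))\to H^0(X_R,\omega_X(jH))
$$
is surjective for all $l$, with nonzero target. We put $\cL=\omega_X(jH)$. The subsheaves of the pullbacks of $F^n_*\cL$ generated by $H^0(Y,\cL)$ descend to $X$. They increase with $Y$, so they stabilize to a subsheaf $W_n\subset F^n_*\cL$, which is defined over $k_0$.

\begin{lemma}\label{gen}
The generic fiber of $W_n$ is spanned over $K$ by $H^0(X_\eta,\cL)^{1/p^n}$. In particular it is a nonzero vector space over $K_n$.
\end{lemma}

\begin{proof}
Both subspaces are defined over $k_0$, and $x$ is generic. So it suffices to show that $\varinjlim H^0(Y,\cL)$ and $H^0(X_R,\cL)$ have the same image in the fiber $\cL/\mathfrak m_x^{[p^n]}\cL$ of $F^n_*\cL$. The first image is contained in the second by the theorem on formal functions.

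Conversely, choose $Y$ as in Lemma \ref{sesh} with $M>\delta p^n$. Then $jH-\delta p^nE$ is ample. For large $l$ we get
$$
H^1\big(Y,\omega_Y(jp^lH)\otimes\cI_Y^{\,\delta p^{n+l}}\big)=0 .
$$
Write a given $v\in H^0(X_R,\cL)$ as $\mathrm{Tr}^l(w)$. Since $\cI^{\delta p^{n+l}}\subset\cI^{[p^{n+l}]}$, there is a global section $w'$ on $Y$ congruent to $w$ modulo $\cI_Y^{[p^{n+l}]}$. Then $\mathrm{Tr}^l(w')\in H^0(Y,\cL)$ is congruent to $v$ modulo $\cI_Y^{[p^n]}$.
\end{proof}

\subsection{An estimate on moving curves}

\begin{proposition}\label{est}
For any moving curve $C$, the bundle $(\cA_e)_C$ has no line subbundle of positive degree.
\end{proposition}

\begin{proof}
For $n\ge e$ let $M$ be the saturation of $W_n$ in $F^n_*\cL$, and $r$ its rank. By Lemma \ref{gen} it is a nonzero $\cA_e$-module. We estimate $\deg M_C$ from both sides.

The sheaf $M$ is generically generated by global sections on some $Y$. Hence $c_1(M)$ is pseudo-effective, and all quotients of $M_C$ have nonnegative degree. By Lemma \ref{push} we have $\deg M\le rp^{-n}\deg\cL$. The pseudo-effective classes of degree at most $1$ form a compact set. The map $\wedge^rM\to\det M$ induces a nonzero map $\det M_C\to\nu^*\det M$. Therefore
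$$
\deg M_C\le c_1(M)\cdot C\le c\,r\,p^{-n},
$$
where $c$ does not depend on $n$.

Suppose $\ell\subset(\cA_e)_C$ is a line subbundle of positive degree. Let $Q$ be the image of the multiplication $\ell\otimes M_C\to M_C$. At the generic point of $C$ the module $M$ is free over $\cA_e$, so $\rk Q\ge r/\rk\cA_e$. Both $Q\otimes\ell^{-1}$ and $M_C/Q$ are quotients of $M_C$. Hence
$$
\deg M_C\ge\deg Q\ge r/\rk\cA_e .
$$
For large $n$ the two estimates contradict each other.
\end{proof}

\subsection{Proof of Theorem \ref{flat}}
\mbox{}

$1^\circ$ \emph{Separability.} Let $x'$ be another generic point of $X$ lying on $\Phi$. Join $x$ and $x'$ by an irreducible curve in $\Phi$, with normalization $C$. For $u\in R$, the element $u^{1/p}$ gives a section of $(\cA_1)_C$. By Proposition \ref{est} this section is either zero or nowhere zero. Thus $u\in\mathfrak m_x^{[p]}$ if and only if $u\in\mathfrak m_{x'}^{[p]}$.

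It follows that the Pl\"ucker coordinates of the kernel of
$$
K\otimes_{k(S)}k(S)^{1/p}\to K^{1/p}
$$
have ratios which are constant on $\Phi$. These ratios are algebraic over $k(S)$, so they lie in $k(S)$. Hence the kernel comes from a subspace of $k(S)^{1/p}$, and it is zero. By MacLane's criterion $K/k(S)$ is separable. So it is a regular extension, and $\rk\cA_e=p^{e\delta}$.

$2^\circ$ \emph{A lower bound for $\mu(\cA_n)$.} Let $v_1,\dots,v_b$ be a $k(S)$-basis of $H^0(X_\eta,\cL)$. The ring $K\otimes_{k(S)}K$ is a Noetherian domain. By Krull's intersection theorem, the relative jets of $v_1,\dots,v_b$ of some finite order are linearly independent over $K$. So there is a $k(S)$-linear rational differential operator $\theta$ with $\theta(v_1)=1$ and $\theta(v_i)=0$ for $i>1$. It maps $\cL$ into $\cO(G)$ for some effective divisor $G$.

For large $n$ it gives an $\cO_X$-linear map $F^n_*\cL\to F^n_*\cO(G)$. By Lemma \ref{gen} the image of $W_n$ has generic fiber $K_n$. Hence the saturation $\cA_n'$ of $\cA_n$ in $F^n_*\cO(G)$ is generically generated by global sections on some $Y$, and $\deg\cA'_n\ge0$.

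Let $\mathrm{ord}$ be the valuation of a prime divisor of $X$, extended to $K_n$. At this divisor $\cA_n$ is a discrete valuation ring, and $\cA_n'=a^{-1}\cA_n$ with $0\le\mathrm{ord}(a)\le p^{-n}\mathrm{ord}(G)$. The length of $\cA_n'/\cA_n$ over $\cO_X$ is $\mathrm{ord}(a)\rk\cA_n$. Therefore
$$
\mu(\cA_n)\ge-p^{-n}\deg G.
$$

$3^\circ$ \emph{Conclusion.} For $n\ge e$ we regard $\cA_n$ as a sheaf on the normal variety $\Spec\cA_e$. By $1^\circ$ the map
$$
\cA_n\otimes_{\cA_e}\cO_X^{1/p^e}\to\cO_X^{1/p^n}
$$
is generically injective. By Lemma \ref{push} the degree of $\cA_n$ on $\Spec\cA_e$ is thus at most $0$. Taking the direct image on $X$, we get $\mu(\cA_n)\le\mu(\cA_e)$.

Letting $n\to\infty$ in $2^\circ$ gives $\mu(\cA_e)\ge0$. Since $\mu_{\max}(F^e_*\cO_X)\le0$, the reflexive sheaf $\cA_e$ is semistable of degree $0$. It is numerically flat by Propositions \ref{crit} and \ref{est}. \qed

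\section{Irregularity of \'etale coverings}

In this section $k=\Fbar$, and we prove the following theorem. The algebras $\cA_e$ are defined from $s$ as before.

\begin{theorem}\label{irr}
Let $X$ be nonpositive of dimension $d\ge2$ over $\Fbar$. Let $s:X\dashrightarrow S$ be a dominant rational map to a projective variety of dimension $\delta\ge1$. Suppose that
\begin{enumerate}
\item[(i)] an open subset of $X$ is proper over a dense open subset of $S$, with geometrically integral generic fiber $X_\eta$;
\item[(ii)] all $\cA_e$ are numerically flat bundles.
\end{enumerate}
Then $q(Y)\ge\delta$ for some connected finite \'etale covering $Y$ of $X$.
\end{theorem}

The inclusion $\cO_{X_\eta}\otimes_{k(S)}k(S)^{1/p^e}\subset\cA_e|_{X_\eta}$ is an equality, because both sides are bundles of degree $0$ and of the same rank. So $\cA_e$ is trivial on $X_\eta$.

\subsection{Roots of a divisor}
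Embed $S$ in a projective space. Let $D$ be a member of the linear system without fixed components on $X$ which defines $s$. The map $s$ need not be a morphism. To deal with its base points we use a theorem of G.~Faltings.

\begin{theorem}\label{falt} \mbox{\rm (\cite{Fa})}
Let $(A,\mathfrak m)$ be a complete Noetherian local domain, and $\mathfrak a\subset\mathfrak m$ an ideal generated by at most $\dim A-2$ elements. Then any meromorphic function on the formal completion of $\Spec A\setminus\{\mathfrak m\}$ along $V(\mathfrak a)$ belongs to the field of fractions of $A$.
\end{theorem}

\begin{proposition}\label{root}
The divisor $D$ is nef. For each $e\ge1$ there is a vector bundle $E_e\ne0$, trivial on $X_\eta$, such that $(F^{e*}E_e)(-D)$ is numerically flat and has $\cO_X$ as a quotient.
\end{proposition}

\begin{proof}
$1^\circ$ Put $\mathcal R_e=F^{e*}\cA_e\subset\mathcal P_e$, and let $J_e$ be its augmentation ideal. The sheaves $J_e^i/J_e^{i+1}$ are numerically flat, by Proposition \ref{known} (3). The maps $\mathcal R_{e+1}\to\mathcal R_e$ are generically surjective, hence surjective. The bundle $U=J_e/J_e^2$ has rank $\delta$ and does not depend on $e$. It injects into $\Omega^1_X$ and has degree $0$. So it is a subbundle on an open set $X^\circ$ whose complement has codimension at least $2$.

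Let $P$ be a point of $X$, not necessarily closed, and $O$ its completed local ring. Lift a basis of $U\otimes O$ to elements $\xi_1,\dots,\xi_\delta\in\varprojlim J_e\otimes O$. Comparing ranks, we obtain
$$
\varprojlim\mathcal R_e\otimes O=O[[\xi_1,\dots,\xi_\delta]]\ \subset\ \varprojlim\mathcal P_e\otimes O=O[[y_1,\dots,y_d]].
$$

Choose sections $\sigma_0,\sigma_1$ of our linear system without common component. Let $E_e\subset F^e_*\cO(D)$ be the saturated subsheaf with generic fiber $K_e\sigma_0^{1/p^e}$. It contains $\sigma_1^{1/p^e}$. We call $P$ \emph{good} if the evaluation map $F^{e*}E_e\to\cO(D)$ is surjective at $P$ for all $e$. In that case $E_e$ contains $u^{1/p^e}$ for some local generator $u$ of $\cO(D)$, and then $E_e=\cA_eu^{1/p^e}$ near $P$. We show by induction on the codimension that every $P$ is good.

$2^\circ$ Since $\sigma_1/\sigma_0\in k(S)$, the function $g=p_2^*(\sigma_1/\sigma_0)$ lies in $\mathrm{Frac}(O)[[\xi]]$. We claim that it lies in the field of fractions of $O[[\xi]]$.

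If $P\in X^\circ$, then $\xi$ extends to a system of formal coordinates. Setting the other coordinates equal to $0$ in $g\,p_2^*\sigma_0=p_2^*\sigma_1$ proves the claim.

If $P\notin X^\circ$, then $\dim O\ge2$. By induction, on the punctured spectrum of $O$ the $F^{e*}E_e$ are invertible $\mathcal R_e$-modules with surjective transition maps. On an affine open subset $W$ we can choose compatible generators. Expressing $p_2^*\sigma_0$ and $p_2^*\sigma_1$ by them, we write $g$ as a quotient of two elements of $\cO(W)[[\xi]]$. The claim follows from Theorem \ref{falt} with $A=O[[\xi]]$ and $\mathfrak a=(\xi_1,\dots,\xi_\delta)$.

$3^\circ$ Write $g=h_1/h_0$ with $h_0,h_1$ coprime in the regular local ring $O[[\xi]]$. Since $p_2$ is flat, $p_2^*\sigma_0$ and $p_2^*\sigma_1$ are coprime in $O[[y]]$. Hence $h_i=w\,p_2^*\sigma_i$ for some $w\in O[[y]]$.

Suppose that $w$ has a prime factor $w_0$. The prime $\mathfrak p=(w_0)\cap O[[\xi]]$ has height at least $2$. So it contains elements $a,b$ whose absolute differentials are independent modulo $\mathfrak p$. Modulo $w_0$, both $da$ and $db$ are multiples of $dw_0$. Therefore $w_0$ divides all maximal minors of $(\partial\xi_i/\partial y_l)$. Setting $y=0$, we find a nonunit of $O$ dividing all maximal minors of $U\to\Omega^1_X$. This is impossible, as $X\setminus X^\circ$ has codimension at least $2$.

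So $w$ is a unit. Then $p_2^*\sigma_0/h_0$ generates $p_2^*\cO(D)$, and its truncations lie in the saturated submodules $F^{e*}E_e\otimes O$. Thus $P$ is good.

$4^\circ$ We conclude that $E_e$ is an invertible $\cA_e$-module, generated on $X_\eta$ by $\sigma_0^{1/p^e}$. Moreover $F^{e*}E_e$ is filtered with graded pieces $(J_e^i/J_e^{i+1})(D)$. This proves the second assertion.

Finally let $C\subset X$ be any curve and $P\in C$. For large $e$ we have $\sigma_0\notin\mathfrak m_P^{[p^e]}\cO(D)$, so the section $\sigma_0^{1/p^e}$ of $E_e$ does not vanish at $P$. Thus $\cO(-D)|_C$ has a nonzero map to a numerically flat bundle, and $D\cdot C\ge0$.
\end{proof}

\subsection{The fundamental group scheme}
Let $\cC$ be the category of numerically flat bundles on $X$ which are trivial on $X_\eta$. It is a Tannakian category, closed under numerically flat subquotients. Fix a base point, and let $\Pi$ be the corresponding group scheme. Fix a finite field $k_0$ over which $X$, $s$ and the base point are defined.

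By boundedness, any object $V$ satisfies $F^{a*}V\cong F^{b*}V$ for some $a\ne b$. So it is essentially finite by \cite{LS}. Thus $\Pi$ is profinite, and it is a quotient of Nori's fundamental group scheme \cite{No}. We denote its identity component by $\Pi^0$.

For a profinite group scheme $G$, let $G[F^e]$ be the kernel of $F^e:G\to G^{(p^e)}$. Let $G_e\subset G$ be the subgroup defined by the ideal of functions $f$ with $f^{p^e}=0$. Then $(G_e)^{(p^e)}$ is the image of $F^e$. In particular $|G[F^e]|=[G:G_e]$ if $G$ is finite. Orders and indices are always those of group schemes.

\begin{lemma}\label{index}
We have $[\Pi:\Pi_e]\le p^{e\delta}$. Any finite subquotient $Q$ of $\Pi$ satisfies $|Q[F^e]|\le p^{e\delta}$.
\end{lemma}

\begin{proof}
Let $Q$ be a finite quotient of $\Pi$, and $Z\to X$ the corresponding $Q$-torsor. The absolute Frobenius $F^e$ of $Z$ induces a map $X\to Z/Q_e$ over $F^e:X\to X$. It gives an algebra homomorphism $\mathcal B\to F^e_*\cO_X$, where $\mathcal B\in\cC$ corresponds to $\cO(Q/Q_e)$. The image has degree $0$ by Lemma \ref{push}, so the kernel belongs to $\cC$. It corresponds to a proper $Q$-stable ideal of $\cO(Q/Q_e)$, hence it is zero.

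Since $\mathcal B$ is generated by global sections on $X_\eta$, its image lies in $\cA_e$. So $[Q:Q_e]\le p^{e\delta}$. Finally, $|Q[F^e]|$ does not increase on passing to subgroups, and $[Q:Q_e]$ does not increase on passing to quotients.
\end{proof}

The group $\Gal(k/k_0)$ acts semilinearly on $\Pi$. We call a closed subgroup of $\Pi$ \emph{rational} if it is normal and stable under this action. The rational open subgroups are cofinal among the open subgroups.

\begin{lemma}\label{ab}
An infinite rational subgroup $N\subset\Pi^0$ has infinite abelianization.
\end{lemma}

\begin{proof}
Fix $e$. Let $Q$ run over the images of $N$ in the quotients of $\Pi$ by rational open subgroups. Conjugation makes $\cO(Q[F^e])$ a representation of $\Pi$ of dimension at most $p^{e\delta}$. The corresponding bundle is isomorphic to its Galois conjugates, so it is defined over $k_0$ by Lang's theorem. By boundedness there are only finitely many such bundles. Hence one open subgroup of $\Pi$ centralizes all the $Q[F^e]$. It contains $N_n$ for some $n$.

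By Lemma \ref{index} the heights of the groups $Q$ are unbounded. Take $Q$ of height $h\ge n+e$. Then $Q_{h-e}$ has height $e$, so it lies in $Q[F^e]$. It also lies in the image of $N_n$, so it is commutative. Its Frobenius twist is a quotient of $Q$. Thus $N$ has a commutative quotient of height $e$, for every $e$.
\end{proof}

\begin{proposition}\label{bottom}
Any infinite rational subgroup of $\Pi^0$ contains an infinite closed commutative subgroup $N$ with one of the following properties:
\begin{enumerate}
\item[(a)] $N$ is normal in $\Pi$ and is killed by $p$;
\item[(b)] $N$ is centralized by an open subgroup of $\Pi$ containing $\Pi^0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a subquotient $G$ of $\Pi^0$ we define an integer $\lambda(G)$ by
$$
p^{\lambda(G)}=[G:G_1]/|G[F]|.
$$
Both terms are finite by Lemma \ref{index}. For a normal subgroup $G'$ with quotient $G''$ we have
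$$
[G:G_1]=[G'':G''_1]\,[G':G'\cap G_1],\qquad
[G'\cap G_1:G'_1]=\frac{|G'[F]|\,|G''[F]|}{|G[F]|}.
$$
So $\lambda$ is additive, and it vanishes on finite groups. Any $G$ has an open normal subgroup with trivial Frobenius kernel. A nontrivial group $G$ with $G[F]=1$ is infinite and has $G_1\ne G$. Hence $\lambda(G)>0$ whenever $G$ is infinite.

Intersecting the given subgroup with a rational open subgroup, we may assume that its Frobenius kernel is trivial. By Lemma \ref{ab}, $\lambda$ decreases strictly along its derived series, as long as the terms are nontrivial. The last nontrivial term $N$ is rational, commutative and infinite. If the kernel of $p$ on $N$ is nontrivial, then this kernel is infinite and satisfies (a).

Otherwise $\lambda(N/pN)=0$, so $N/pN$ is finite. Thus $N=\varprojlim\mathcal G[p^n]$ for a nonzero $p$-divisible group $\mathcal G$, on which $\Pi$ acts. We use the following facts on isoclinic $p$-divisible groups over $k$ \cite[Section 4.1]{CS}. The functor of homomorphisms, on all $k$-algebras, is zero if the source has larger slope than the target, and it is pro-\'etale if the slopes are equal. So we may replace $\mathcal G$ by its part of largest slope, and then $\Pi^0$ acts trivially.

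Now $\mathcal G$ is defined over $k_0$. The action of $\pi_1(X)$ on $\mathrm{End}(\mathcal G)$ by left multiplication extends to a continuous action of $\pi_1(X)\rtimes\Gal(k/k_0)$. By Proposition \ref{padic} an open subgroup of $\pi_1(X)$ fixes a nonzero endomorphism. The image of this endomorphism in $N$ satisfies (b).
\end{proof}

\subsection{Proof of Theorem \ref{irr}}\label{end4}
Suppose that $q(Y)<\delta$ for all $Y$.

$1^\circ$ An open subgroup $\Pi_Y\supset\Pi^0$ of $\Pi$ corresponds to a connected \'etale covering $Y$ with $Y_\eta=X_\eta\otimes_{k(S)}k'$, for a finite separable extension $k'$ of $k(S)$. Such a $Y$ again satisfies the hypotheses of the theorem. Consider the kernel $\mathcal K_Y$ of $\Pic^\tau_Y\otimes k'\to\Pic_{Y_\eta/k'}$. Geometrically it is an extension of a finite group scheme by an Abelian subvariety $B_Y$ of $\Pic^\tau_Y$, and $B_Y$ is defined over $k$ by rigidity. We replace $X$ by a covering for which $\dim B_Y$ is maximal.

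Let $a:X\to A$ be the map to the dual of $B_X$. It contracts $X_\eta$. Since $B_X$ injects into $\Pic_X$, it induces a surjection $\Pi\to\varprojlim A[n]$. The kernel $\Pi'$ is rational. Put $j=\delta-\dim A\ge1$. Since $|A[F^e]|=p^{e\dim A}$, Lemma \ref{index} gives
\begin{equation}\label{upper}
[\Pi':\Pi'\cap\Pi_e]\le p^{ej}.
\end{equation}
The Cartier dual of any finite commutative quotient of $\Pi_Y$ embeds in $\mathcal K_Y$, because the corresponding torsor is constant on $Y_\eta$. Moreover $B_X\to B_Y$ is an isogeny, by maximality. Dualizing, we obtain
\begin{equation}\label{fin}
\mbox{the image of $\Pi'\cap\Pi_Y$ in $\Pi_Y^{\mathrm{ab}}$ is finite.}
\end{equation}

The map $a$ factors rationally through $S$. So there is a subvariety $T\subset X$ of dimension $j$, contracted by $a$, on which $s$ is generically defined and generically finite. The divisor $D|_T$ is nef and big, so $D^j\cdot T>0$. The universal $\Pi$-torsor reduces to $\Pi'$ over $T$.

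$2^\circ$ Let $V$ be the fiber of $E_e$ at the base point. By Proposition \ref{root} the algebra $\mathcal End(E_e)$ belongs to $\cC$, so it gives a homomorphism $\Pi\to\mathrm{PGL}(V)$. For a subgroup $G\subset\Pi$ we put $\widetilde G=G\times_{\mathrm{PGL}(V)}\mathrm{GL}(V)$. This is a central extension of $G$ by $\mathbb G_m$. The bundle $E_e$ is associated with a $\widetilde\Pi$-torsor. We say that a representation of $\widetilde G$ has weight $m$ if $z\in\mathbb G_m$ acts by $z^m$.

Suppose that $G\subset\Pi'$ has finite index $r$, and that $\widetilde G$ has a character of weight $m>0$. The induced representation of $\widetilde{\Pi'}$ gives a bundle $\mathcal W$ of rank $r$ on $T$. The bundle $\mathcal W\otimes(E_e^\vee)^{\otimes m}$ comes from a representation of $\Pi'$, so it has numerically trivial Chern classes. Hence $\ch(\mathcal W)\equiv r\exp(mD/p^e)$. The degree of $j!\,\ch_j(\mathcal W)$ is an integer, and it is positive. Therefore
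\begin{equation}\label{lower}
[\Pi':G]\ \ge\ \frac{p^{ej}}{m^j\,(D^j\cdot T)}.
\end{equation}

The quotient $(F^{e*}E_e)(-D)\to\cO_X$ is a morphism in $\cC$. It gives a hyperplane of $V^{(p^e)}$ which is stable under $\Pi$, acting through the Frobenius. So $\Pi_e$ stabilizes a hyperplane of $V$, and $\widetilde{\Pi_e}$ has a character $\tau$ of weight $1$. By \eqref{lower} the indices $[\Pi':\Pi'\cap\Pi_e]$ are unbounded. Since $\Pi_e$ contains $\Pi_{\mathrm{red}}$, the group $\Pi'\cap\Pi^0$ is infinite.

$3^\circ$ Choose $N\subset\Pi'\cap\Pi^0$ as in Proposition \ref{bottom}. It is infinite and $\bigcap_e\Pi_e=\Pi_{\mathrm{red}}$, so $[N:N\cap\Pi_e]\to\infty$.

In case (a), the $p$-th powers and the commutators of $\widetilde N$ lie in $\mathbb G_m$, and the commutators are killed by $p$. So $\chi(n)=n^{p^2}$ is a character of $\widetilde N$ of weight $p^2$, invariant under conjugation by $\widetilde\Pi$. On $\widetilde N\cap\widetilde{\Pi_e}$ it agrees with $\tau^{p^2}$. Hence we get a character of weight $m=p^2$ of $\widetilde G$, where
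$$
G=N\cdot(\Pi'\cap\Pi_e).
$$

In case (b), let $\Pi_Y$ centralize $N$. The commutator gives a bimultiplicative pairing $\Pi_Y\times N\to\mathbb G_m$. By \eqref{fin} its restriction to $(\Pi'\cap\Pi_Y)\times N$ is killed by an integer $m$ independent of $e$. So $\widetilde N/\mu_m$ is central in $\widetilde G/\mu_m$, where
$$
G=N\cdot(\Pi'\cap\Pi_Y\cap\Pi_e).
$$
Over $k$, a character of a closed subgroup of a commutative affine group scheme extends to the whole group. We extend $\tau^m$ from $(\widetilde N\cap\widetilde{\Pi_e})/\mu_m$ to $\widetilde N/\mu_m$, and get a character of weight $m$ of $\widetilde G$.

In both cases $m$ is independent of $e$, and \eqref{upper} gives $[\Pi':G]=o(p^{ej})$. This contradicts \eqref{lower}. \qed

\section{Virtual abelianity of fundamental groups}

Now $k$ is any algebraically closed field of characteristic $p$.

\begin{theorem}\label{main}
Let $X$ be a nonpositive variety over $k$. There is a connected finite \'etale covering $Y\to X$ whose Albanese map is surjective and induces an isomorphism $\pi_1(Y)\cong\pi_1(\Alb(Y))$.
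\end{theorem}

\begin{proof}
The case $d\le1$ is clear. The assertion is invariant under extension of $k$, so we may assume that we are in the situation of Section 3. If $\delta=0$, then $\pi_1(X)$ is finite and we take the universal covering. So we suppose $\delta\ge1$, and we arrange $(\ast)$ by a covering.

$1^\circ$ We first find a covering with $q\ge\delta$. By Theorem \ref{flat} the generic fiber of $s$ is geometrically integral. Spread out $X$, $H$ and $s$ over a variety over $\Fbar$. After shrinking the base, any closed fiber $s_0:X_0\dashrightarrow S_0$ satisfies hypothesis (i) of Theorem \ref{irr}, and $X_0$ is nonpositive. Let us check hypothesis (ii).

Specialize $X$ to $X_0$ along a discrete valuation ring. We use the relative Frobenius here, which twists the varieties but does not affect numerical flatness. Let $\cA$ be the flat limit of $\cA_e\subset F^e_*\cO_X$. It is a subsheaf of $F^e_*\cO_{X_0}$, and it agrees with the algebra $\cA_e$ of $s_0$ on the smooth locus of $s_0$. We have $\deg\cA=0$ and $\ch_2(\cA)\cdot H^{d-2}=0$. By Lemma \ref{push} its reflexive hull is semistable and saturated, so the hull is the algebra $\cA_e$ of $s_0$. Passing to the hull does not decrease $\ch_2\cdot H^{d-2}$. By Proposition \ref{known} (2) the hull is numerically flat.

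Theorem \ref{irr} gives an \'etale covering of $X_0$ with $q\ge\delta$. It lifts to a covering of $X$ with the same first Betti number $2q$. Replacing $X$ by this covering, we may assume $q(X)\ge\delta$.

$2^\circ$ Let $a:X\to A$ be the Albanese map. The map $H^0(A,\Omega^1_A)\to H^0(X,\Omega^1_X)$ is injective \cite{Ig}. The saturation of the subsheaf generated by these forms is generically generated by global sections, and has degree at most $0$. So it is a trivial bundle, and it equals $a^*\Omega^1_A$. Hence $a$ is surjective, and it is smooth outside a subset of codimension at least $2$ in $X$. Since $a$ contracts small subvarieties, we get $\dim A=\delta$.

Let $Y\to X$ be a connected \'etale Galois covering with group $G$, and $Y\to A_Y\to A$ the Stein factorization. Any prime divisor of $A_Y$ is dominated by a prime divisor of $Y$, along which $Y\to A$ is generically smooth. So $A_Y\to A$ is \'etale in codimension $1$, and it is \'etale by Zariski--Nagata purity. Thus $A_Y$ is an Abelian variety. For $Y=X$ this gives $A_X=A$, by the universal property. So $a$ has connected fibers, and $\Phi$ is its fiber through $x$.

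By $(\ast)$ the preimage of $\Phi$ in $Y$ has $|G|$ connected components. Hence $A_Y\to A$ has degree $|G|$, and $Y=X\times_AA_Y$. Therefore $\pi_1(X)\to\pi_1(A)$ is injective. It is surjective because $a$ has connected fibers.
\end{proof}

\appendix

\section{Proof of Proposition \ref{shaf}}\label{app}

We follow \cite{Ko} and \cite{Ca1}. A variety $Z$ over $X$ is small if and only if the absolute Galois group of $k(Z)$ has finite image in $\pi_1(X)$. So for a dominant map $Z'\to Z$, the variety $Z'$ is small if and only if $Z$ is. Smallness is also preserved by $\mathrm{Aut}(k/k_0)$ and by extensions of the algebraically closed base field.

\begin{lemma}\label{small}
Let $Z$ be a variety over $X$, and $Z\to B$ a dominant morphism. Suppose that the components of the geometric generic fiber are small, and that a small subvariety $C\subset Z$ dominates $B$. Then $Z$ is small.
\end{lemma}

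\begin{proof}
We may assume that $Z$ is normal. Let $\Gamma$ be the image of $\pi_1(Z)$ in $\pi_1(X)$, and $\Gamma_0$ the finite normal subgroup coming from the geometric generic fiber. Over the generic point of $B$, the coverings corresponding to $\Gamma/\Gamma_0$ are extensions of the field of constants. Since $k(C)$ is finitely generated over that field, its Galois group has open image in $\Gamma/\Gamma_0$. This image is finite, so $\Gamma$ is finite.
\end{proof}

Let $\Psi$ be a small subvariety of maximal dimension among those containing a generic point. It is defined over an algebraically closed field $k_1$ of finite transcendence degree over $k_0$. Let $z\in\Psi$ be generic over $k_1$. It is then a generic point of $X$.

Let $Z$ be any small subvariety through $z$. We spread out the pair $(Z,z)$ over a $k_1$-variety. The section given by $z$ dominates $\Psi$, so the total space is small by Lemma \ref{small}. The closure of its image is a small subvariety containing both $\Psi$ and $Z$. By maximality $Z\subset\Psi$.

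The group $\mathrm{Aut}(k/k_0)$ is transitive on generic points. Hence each generic point $x$ lies on a largest small subvariety $\Psi_x$, and $x$ is generic on $\Psi_x$ over its field of definition. This field is purely inseparable over a subfield of $k_0(x)$, because $\Psi_x$ is invariant under $\mathrm{Aut}(k/k_0(x))$. Let $k_0(S)$ be the algebraic closure of this subfield in $k_0(x)=k_0(X)$, and $S$ a normal projective model. The geometric generic fiber of $s:X\dashrightarrow S$ is irreducible, with support $\Psi_x$.

Let $X'$ be the normalized graph of $s$, with its morphism $s':X'\to S$. It is flat over a neighborhood of $t=s(x)$. We claim that a small curve $C\subset X'$ which meets $X'_t$ is contained in $X'_t$. Otherwise $B=s'(C)$ is a curve through $t$. Its generic point lies over the generic point of $S$ over $k_0$. So $s'^{-1}(B)$ has a unique component $Z$ dominating $B$, and $Z$ contains $C$ and $X'_t$. By Lemma \ref{small} it is small. Its image in $X$ is then a small subvariety through $x$ which is larger than $\Psi_x$, a contradiction.

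A curve contracted by $X'\to X$ is small and is not contracted by $s'$. By the claim no such curve meets $X'_t$. So $X'\to X$ is an isomorphism near $X'_t$, by Zariski's main theorem. This proves (1), and the claim gives (3).

Finally, $\Phi$ is a base change of the generic fiber of $s$ over $k_0$, which is a regular scheme. Hence $\Phi$ is geometrically unibranch, and it has the same fundamental group as the normalization of $\Psi_x$. This proves (2). \qed

\end{document}
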